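\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{fact}[definition]{Fact}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\pr{\mathbb{P}}
\newcommand\Erw{\mathbb{E}}
\newcommand\eul{\mathrm{e}}
\newcommand\vol{\operatorname{vol}}
\newcommand\vI{\boldsymbol{I}}
\newcommand\vX{\boldsymbol{X}}
\newcommand\one{\mathbf{1}}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\ph{\varphi}

\begin{document}

\title{Dense amorphous sphere packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Parisi and Zamponi predicted that amorphous packings of equal balls in $\RR^d$ exist up to density $(1+o(1))2^{-d}d\ln d$.
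Campos, Jenssen, Michelen and Sahasrabudhe reached half of this value.
We show that the full value is attained, by a random packing whose first $d$ correlation functions are those of a Poisson process up to a factor $1+o(1)$, apart from the hard core and a thin layer around it.
Throughout the same range of densities we prove that the entropy of the hard sphere model is at least the value predicted by Frisch and Percus, up to a factor $1+O(1/d)$.
The entropy bound holds for the translates of any convex body.
The construction sweeps through space in one direction and keeps the placement probabilities in balance by means of a martingale.
\hfill{\em MSc: 52C17, 82B21, 60G55, 05C69}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
How densely can equal balls be packed in high dimension if the packing is to remain disordered, and how many such packings are there?
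These questions concern the hard sphere model, the basic mathematical model of a fluid and of a glass.
Statistical physics offers precise answers in the limit $d\to\infty$.

To state them, consider balls of diameter one whose centres have $\rho$ points per unit volume, and let $\kappa_d$ be the volume of the ball of radius one.
The {\em reduced density} $\ph=\rho\kappa_d$ is the mean number of centres within distance one of a random point.
The balls fill a fraction $2^{-d}\ph$ of space.

The first prediction is due to Frisch, Rivier and Wyler~\cite{FRW} and to Frisch and Percus~\cite{FP}.
It says that in the fluid the centres are uncorrelated except for the hard core, and that only the second virial coefficient matters.
Thus, $N$ independent random balls should form a packing with probability
\begin{align}\label{eqFP}
\exp\left(-(1+o(1))\ph N/2\right),
\end{align}
as if their $\ph N/2$ expected overlaps were independent events.
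The second prediction is due to Parisi and Zamponi~\cite{PZ}.
According to their replica computation the fluid branch ends in a glass transition, and amorphous packings cease to exist, at reduced densities that are both equal to
\begin{align}\label{eqPZ}
(1+o(1))\,d\ln d.
\end{align}

Rigorous results have stayed a factor of two away from both predictions.
Jenssen, Joos and Perkins~\cite{JJP} bounded the probability of a packing below by $\exp(-(1+o(1))\ph N)$ at a reduced density $\ph\sim d\ln(2/\sqrt3)$.
Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} used a random greedy process to construct packings with $\ph\sim\frac12d\ln d$.

In this paper we remove both factors of two.
We first construct amorphous packings all the way up to \eqref{eqPZ}.
Then we show that \eqref{eqFP} is a valid lower bound in this entire range.
We do not prove the converse statements, that no amorphous packing is denser than \eqref{eqPZ} and that \eqref{eqFP} is also an upper bound.
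Proposition~\ref{Prop_converse} shows that the latter would determine the exponential order of the optimal sphere packing density.

\subsection{Amorphous packings}
A {\em random packing} is a point process $\vX$ in $\RR^d$ whose points have pairwise distances at least one.
Its {\em $k$-th correlation function} $\rho_k$, if it exists, is defined by
\begin{align*}
\Erw\sum_{x_1,\ldots,x_k\in\vX\text{ distinct}}f(x_1,\ldots,x_k)=\int_{(\RR^d)^k}f\rho_k
\end{align*}
for all measurable $f\geq0$.
A Poisson process of intensity $\rho$ has $\rho_k\equiv\rho^k$.
In a packing $\rho_k$ must vanish whenever two of its arguments are at distance less than one.
The first theorem produces a packing that shows essentially no other structure.
Let
\begin{align}\label{eqphistar}
\ph_*=\ph_*(d)=d\ln d-3d\ln\ln d.
\end{align}

\begin{theorem}\label{Thm_packing}
There is $d_0$ such that for all $d>d_0$ and all $1\leq\ph\leq\ph_*$ there exists a random packing in $\RR^d$, invariant under translations and rotations, with the following properties.
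Let $\rho=\ph/\kappa_d$.
For every $1\leq k\leq d$ the correlation function $\rho_k$ exists, and
\begin{enumerate}[(i)]
\item $\rho_k(x_1,\ldots,x_k)\leq(1+d^{-2})\rho^k$ for all $x_1,\ldots,x_k$,
\item $\rho_k(x_1,\ldots,x_k)\geq(1-d^{-2})\rho^k$ if $|x_i-x_j|>1+d^{-2}$ for all $i\neq j$.
\end{enumerate}
In particular, for $\ph=\ph_*$ the packing has density $(1-o(1))2^{-d}d\ln d$.
\end{theorem}

The shell $1\leq|x|\leq1+d^{-2}$ that (ii) leaves out has volume $O(\kappa_d/d)$.
By (i) the packing has no excess of near contacts, no shell structure, and none of the collinear triples or parallelograms that characterise a lattice.
Hence, Theorem~\ref{Thm_packing} confirms the existence part of the prediction \eqref{eqPZ}.

\subsection{The entropy}
The second result does not depend on the shape of the particles.
Let $K\subset\RR^d$ be a convex body and let $B=K-K$.
Then $x+K$ and $y+K$ intersect iff $x-y\in B$.
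Accordingly, the reduced density is now $\ph=\rho\vol(B)$.
Let $\Lambda_N$ be a cube of volume $N/\rho$, and let $P_N$ be the probability that $N$ independent uniform points $x_1,\ldots,x_N\in\Lambda_N$ satisfy $x_i-x_j\notin B$ for all $i\neq j$.
The {\em entropy} per particle, relative to the ideal gas, is
\begin{align*}
s_K(\ph)=\liminf_{N\to\infty}\frac1N\ln P_N.
\end{align*}
The prediction \eqref{eqFP} reads $s_K(\ph)\sim-\ph/2$.

\begin{theorem}\label{Thm_entropy}
There is $d_0$ such that for all $d>d_0$, all convex bodies $K\subset\RR^d$ and all $1\leq\ph\leq\ph_*$ we have
\begin{align*}
s_K(\ph)\geq-\left(1+\frac{20}d\right)\frac\ph2.
\end{align*}
\end{theorem}

Theorem~\ref{Thm_entropy} yields a bound on the pressure.
For an activity $\lambda>0$ let $\Xi(\Lambda)$ be the sum over $N\geq0$ of $\lambda^N/N!$ times the volume of the set of packings $(x_1,\ldots,x_N)\in\Lambda^N$.
The {\em reduced pressure} $\pi_K(\lambda)$ is the limit of $\vol(B)\ln\Xi(\Lambda)/\vol(\Lambda)$ along growing cubes, which exists by standard arguments~\cite{Ruelle}.

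\begin{corollary}\label{Cor_pressure}
Let $\hat\lambda=\lambda\vol(B)$.
If $\hat\lambda\to\infty$ as $d\to\infty$ and $\hat\lambda\leq d^{\,d}$, then
$\pi_K(\lambda)\geq(\frac12-o(1))\ln^2\hat\lambda$.
\end{corollary}

This is the Frisch--Percus value of the pressure.
For balls the bound was obtained in~\cite{JJP} for exponentially large $\hat\lambda$ below $(2/\sqrt3)^d$.

Finally, the following elementary estimate indicates what a converse to Theorem~\ref{Thm_entropy} would entail.

\begin{proposition}\label{Prop_converse}
Let $\ph\geq1$ and $\beta>0$.
If $K$ admits a translative packing of reduced density greater than $\eul^{\beta d}\ph$, then $s_K(\ph)\geq-1-d\ln(2/\beta)$.
\end{proposition}

Thus, suppose that \eqref{eqFP} is exact for balls along a single sequence $\ph=\ph(d)\leq d\ln d$ with $\ph/d\to\infty$.
Then every sphere packing has density at most $2^{-d+o(d)}$.
The known upper bounds are exponentially larger than this, and Torquato and Stillinger~\cite{TS2} conjecture that it is false.

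\subsection{Discussion}
The cluster expansion and its refinements describe the hard sphere model at bounded reduced densities~\cite{MP,Ruelle}.
Spectral gap methods have recently extended uniqueness and analyticity to reduced densities of order $d$~\cite{GJMPPS}.
Theorem~\ref{Thm_entropy} reaches further by a factor of order $\ln d$.
Torquato and Stillinger~\cite{TS1} exhibited a random packing whose correlations tend to those of the pure hard core as $d\to\infty$.
It has reduced density one, whereas Theorem~\ref{Thm_packing} achieves the same decorrelation up to $\ph_*$.

The closest earlier work is that of Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS}.
They discretise space and find a large independent set in a graph whose codegrees are smaller than its degrees by a polylogarithmic factor.
We follow them in this reduction.
Schildkraut~\cite{Schildkraut} extended their bound to arbitrary norms, and we use the same tools from convex geometry~\cite{Petty,Schmuck} to treat general $K$.

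If order is permitted, then denser packings exist.
Klartag~\cite{Klartag} constructed lattice packings of balls with reduced density $\Omega(d^2)$, and we claim no record for the density as such.
Lattices do not supply the entropy \eqref{eqFP} in our range, though.
Proposition~\ref{Prop_converse} with $\beta=2/d$ turns Klartag's theorem into the bound $s_K(\ph)\geq-1-d\ln d$ for $\ph\leq d^{3/2}$.
This is weaker than Theorem~\ref{Thm_entropy} for all $\ph\leq\ph_*$.
It also shows that \eqref{eqFP} is false for $(2+\varepsilon)d\ln d\leq\ph\leq d^{3/2}$.
Hence, the range of Theorem~\ref{Thm_entropy} is within a factor of $2+o(1)$ of the largest range in which \eqref{eqFP} could be exact.

The factor of two that~\cite{CJMS} leaves open resembles the gap between Shearer's bound $(1-o(1))\ln(\Delta)/\Delta$ on the independence ratio~\cite{Shearer} and the value $(2+o(1))\ln(\Delta)/\Delta$ in random $\Delta$-regular graphs.
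For general graphs that gap is a notorious open problem, and we do not touch it.
What helps in $\RR^d$ is that space can be filled from left to right.
In a process that fills space uniformly, the last particles must avoid centres on all sides.
In a sweep every particle must avoid only the centres in the left half of its exclusion zone.
That a moving front can outperform a homogeneous process is the phenomenon behind spatially coupled codes~\cite{KRU}.
Achlioptas, Hassani, Macris and Urbanke~\cite{AHMU} used it to bound the thresholds of random constraint satisfaction problems.

To control the sweep we rescale the placement probabilities so that they form martingales.
This device goes back to Johansson's colouring argument (see~\cite{MolloyReed}).
A sequential version was used by Martinsson~\cite{Martinsson} to bound the fractional chromatic number of degenerate triangle-free graphs; see also Martinsson and Steiner~\cite{MS}.
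Our graphs contain many triangles and many pairs of vertices with nearly identical neighbourhoods, and we need the exact leading constant.
We deal with this by a retirement rule and a supermartingale for products of weights.
Together they determine the joint occupation probabilities from both sides, and they allow us to count packings.

\subsection{Organisation}
Section~\ref{Sec_pre} contains notation and two facts about convex bodies.
In Section~\ref{Sec_sweep} we define and analyse the sweep on an ordered graph.
Section~\ref{Sec_packings} applies the analysis to a fine grid to prove Theorems~\ref{Thm_packing} and~\ref{Thm_entropy} and Corollary~\ref{Cor_pressure}.
Proposition~\ref{Prop_converse} is proved in Section~\ref{Sec_converse}.

\section{Preliminaries}\label{Sec_pre}

\noindent
From here on $d$ exceeds a sufficiently large absolute constant.
We write $|\cdot|$ for the Euclidean norm and $A|z^\perp$ for the orthogonal projection of $A$ onto the hyperplane $z^\perp$.
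For a convex body $A\subset\RR^d$ let
\begin{align*}
\|z\|_*=\frac{|z|\vol_{d-1}(A|z^\perp)}{\vol(A)}\qquad(z\neq0),\qquad\|0\|_*=0.
\end{align*}
This is a norm, because its numerator is the support function of the projection body of $A$.
Petty's projection inequality bounds the volume of its unit ball.

\begin{fact}[\cite{Petty}]\label{Fact_Petty}
For every convex body $A\subset\RR^d$ we have $\vol\{z:\|z\|_*\leq1\}\leq(\kappa_d/\kappa_{d-1})^d\vol(A)$.
\end{fact}

\noindent
We will combine Fact~\ref{Fact_Petty} with the standard estimate
\begin{align}\label{eqkappa}
\frac{\kappa_d}{\kappa_{d-1}}=\frac{\sqrt\pi\,\Gamma((d+1)/2)}{\Gamma(d/2+1)}\leq\sqrt{2\pi/d}.
\end{align}
The norm $\|\cdot\|_*$ controls the overlap of two translates of $A$.

\begin{lemma}[cf.~\cite{Schmuck}]\label{Lemma_overlap}
For all $z\in\RR^d$ we have $\vol(A\cap(A+z))\leq\exp(-\|z\|_*)\vol(A)$.
If $A$ contains the Euclidean unit ball, then $\|z\|_*\leq d|z|/2$.
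\end{lemma}
\begin{proof}
Fix a unit vector $\theta$ and let $g(t)=\vol(A\cap(A+t\theta))$ for $t\geq0$.
Let $\ell(y)$ be the length of the chord of $A$ in direction $\theta$ above $y\in A|\theta^\perp$.
Then $g(t)=\int\max\{\ell(y)-t,0\}\,\mathrm dy$, and hence $g'(0)=-\vol_{d-1}(A|\theta^\perp)$.
By the Brunn--Minkowski inequality $\ln g$ is concave where it is finite.
Therefore $\ln g(t)\leq\ln g(0)-t\|\theta\|_*$, which is the first assertion.

If $A$ contains the unit ball, then its surface area is at most $d\vol(A)$.
Since the volume of a projection is at most half the surface area, the second assertion follows.
\end{proof}

\section{The sweep}\label{Sec_sweep}

\subsection{Outline}
Let $G$ be a graph on the vertex set $V=\{1,\ldots,n\}$, and let
\begin{align*}
N(v)=\{u<v:u\text{ is adjacent to }v\}
\end{align*}
be the set of earlier neighbours of $v$.
Suppose that $V$ carries a symmetric and reflexive relation, which we call being {\em close}.
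Two vertices that are not close are {\em far}, and a set is {\em scattered} if its elements are pairwise far.
In the application, close vertices are positions whose exclusion zones may overlap substantially.
Note that adjacent vertices can be far.

\begin{definition}\label{Def_adm}
Let $D,m,p>0$ and set
\begin{align}\label{eqabq}
a=pD,\qquad b=(1+2/d)a,\qquad q=p\eul^b.
\end{align}
We call $(G,D,m,p)$ {\em admissible} if the following conditions hold.
\begin{description}
\item[A1] Every vertex $v$ has $|N(v)|\leq D$ and degree at most $2D$, and $2D\leq d^{5d}$.
\item[A2] If $u,v$ are far, then $|N(u)\cap N(v)|\leq2Dd^{-8}$.
\item[A3] Every vertex is close to at most $m$ vertices, and $mq\leq\eul^{-d}$.
\item[A4] We have $1/2\leq a\leq d^2$.
\end{description}
\end{definition}

Since $m\geq1$, condition {\bf A3} implies $q\leq\eul^{-d}$.
Throughout this section we fix an admissible quadruple.
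We are going to construct a random independent set $\vI$ that looks like a $p$-random subset of $V$ on all small scattered independent sets.

\begin{proposition}\label{Prop_corr}
There is a random independent set $\vI$ of $G$ such that the following holds for every scattered set $S$ with $1\leq|S|\leq d$.
\begin{enumerate}[(i)]
\item $\pr[S\subset\vI]\leq(1+3d^{-3})p^{|S|}$.
\item If $S$ is independent, then $\pr[S\subset\vI]\geq(1-\eul^{-d/3})p^{|S|}$.
\end{enumerate}
\end{proposition}

\noindent
Moreover, no single outcome of $\vI$ is very likely.
Hence there must be many independent sets.

\begin{proposition}\label{Prop_count}
Suppose that $\mu=pn\geq d^5$ and let $N\leq(1-1/d)\mu$.
The probability that $N$ independent uniformly random vertices are distinct and form an independent set is at least
\begin{align*}
\frac{\exp(-(1+14/d)a\mu)}{2n+2}.
\end{align*}
\end{proposition}

The plan is to visit the vertices in order and to select each one with a probability equal to its current weight.
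All weights start at $p$.
When a vertex is selected, the weights of its later neighbours drop to zero.
When it is passed over, they rise by just enough to preserve their expectations.
The weight of a vertex that is never blocked should then grow by a factor of about $\eul^a$, and {\bf A3} leaves room for this growth.
A vertex whose neighbourhood behaves abnormally is retired.
The main task is to show that retirement is rare, even after conditioning on the vertex not being blocked.

We define the process in Section~\ref{Sec_process}.
Propositions~\ref{Prop_corr} and~\ref{Prop_count} are proved in Sections~\ref{Sec_corr} and~\ref{Sec_count}.

\subsection{The process}\label{Sec_process}
Let $\eta=d^{-5}$.
Initially $\vI=\emptyset$, no vertex is retired and $y_0(v)=p$ for all $v$.
For $t=1,\ldots,n$ we perform the following steps.
\begin{description}
\item[SW1] Let $W(t)=0$ if $t$ is retired at time $t-1$, and let $W(t)=y_{t-1}(t)$ otherwise.
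Add $t$ to $\vI$ with probability $W(t)$.
\item[SW2] For all $v\in V$ let
\begin{align*}
y_t(v)=\begin{cases}
y_{t-1}(v)\,\one\{t\notin\vI\}/(1-W(t))&\text{if }t\in N(v),\\
y_{t-1}(v)&\text{otherwise.}
\end{cases}
\end{align*}
\item[SW3] Define the {\em loads}
\begin{align*}
L_t(v)=\sum_{u\in N(v),\,u\leq t}W(u),\qquad L_t(v,v')=\sum_{u\in N(v)\cap N(v'),\,u\leq t}W(u).
\end{align*}
A vertex $v$ is {\em retired at time $t$} if $L_t(v)>(1+1/d)a$, or if $L_t(v,v')>\eta$ for some $v'$ far from $v$.
\end{description}

Loads never decrease, so retirement is permanent.
Neither $y_t(v)$ nor any load involving $v$ changes after time $v-1$.
Step {\bf SW2} ensures that $\vI$ is independent.
Let
\begin{align*}
w_t(v)=y_t(v)\,\one\{v\text{ is not retired at time }t\}.
\end{align*}
Thus, $w_t(v)=W(v)$ for all $t\geq v-1$.
The following lemma shows in particular that the process is well defined.

\begin{lemma}\label{Lemma_bounded}
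We have $w_t(v)\leq q$ for all $t$ and $v$.
\end{lemma}
\begin{proof}
We use induction on $t$, the case $t=0$ being clear.
By induction $W(u)\leq q$ for all $u\leq t$, and thus $-\ln(1-W(u))\leq(1+q)W(u)$.
Hence, if $v$ is not retired at time $t$, then
\begin{align*}
y_t(v)\leq p\exp\left((1+q)L_t(v)\right)\leq p\exp\left((1+q)(1+1/d)a\right)\leq q,
\end{align*}
because $q\leq\eul^{-d}$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_corr}}\label{Sec_corr}
Fix a scattered set $S$ with $1\leq|S|\leq d$.
For $v\in S$ let
\begin{align*}
z_t(v)=\begin{cases}y_t(v)&\text{if }t<v,\\ \one\{v\in\vI\}&\text{if }t\geq v.\end{cases}
\end{align*}
Let $\cR$ be the event that some vertex of $S$ is ever retired.
Let $\tau$ be the first time at which this happens, and let $\tau=n$ if $\cR$ does not occur.
Finally, set
\begin{align*}
Z=\prod_{v\in S}z_\tau(v).
\end{align*}
A vertex of $\vI$ is never retired.
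Therefore,
\begin{align}\label{eqZ}
\one\{S\subset\vI\}=Z-Z\,\one\{\cR\}.
\end{align}

The weights of two vertices are correlated only through their common earlier neighbours.
The retirement rule caps this correlation for far vertices.

\begin{lemma}\label{Lemma_product}
Let $T$ be disjoint from $S$, suppose that $S\cup T$ is scattered and let $r=|S|+|T|$.
Then
\begin{align*}
\Erw\Big[Z\prod_{u\in T}w_\tau(u)\Big]\leq p^r\exp(2\eta r^2).
\end{align*}
\end{lemma}
\begin{proof}
Let
\begin{align*}
X_t=\prod_{v\in S}z_t(v)\prod_{u\in T}w_t(u),\qquad R_t=\sum_{\{v,v'\}\subset S\cup T,\ v\neq v'}L_t(v,v').
\end{align*}
We claim that $X_t\exp(-2R_t)$ is a supermartingale.
To see this, condition on the first $t-1$ steps, which determine $W=W(t)$.
Let $s$ be the number of $v\in S\cup T$ with $t\in N(v)$.
Then $R_t-R_{t-1}=\binom s2W$.
Retirement can only decrease $X_t$.
We distinguish three cases.
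\begin{description}
\item[Case 1: $t\notin S$ and $s=0$] we have $X_t\leq X_{t-1}$.
\item[Case 2: $t\notin S$ and $s\geq1$] we have $X_t\leq X_{t-1}\one\{t\notin\vI\}(1-W)^{-s}$.
Hence the conditional expectation of $X_t$ is at most
\begin{align*}
X_{t-1}(1-W)^{1-s}\leq X_{t-1}\exp(2(s-1)W)\leq X_{t-1}\exp\Big(2\binom s2W\Big).
\end{align*}
\item[Case 3: $t\in S$] we have $X_t=0$ unless $t\in\vI$, which happens with probability $W\leq y_{t-1}(t)$.
If $t\in\vI$, then the factor $z_{t-1}(t)=y_{t-1}(t)$ is replaced by one and no other factor increases.
Hence the conditional expectation of $X_t$ is at most $X_{t-1}$.
\end{description}
This proves the claim, and optional stopping yields $\Erw[X_\tau\exp(-2R_\tau)]\leq p^r$.

Now suppose that $X_\tau>0$.
Then no $u\in T$ is retired at time $\tau$, and so $L_\tau(u,v)\leq\eta$ for all other $v\in S\cup T$.
Furthermore, no vertex of $S$ is retired at time $\tau-1$.
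Hence Lemma~\ref{Lemma_bounded} gives $L_\tau(v,v')\leq\eta+q\leq2\eta$ for distinct $v,v'\in S$.
Thus $2R_\tau\leq2\eta r^2$, and the assertion follows.
\end{proof}

Next we bound a high moment of the total weight of an arbitrary set.
Here condition {\bf A3} ensures that close pairs are negligible.

\begin{lemma}\label{Lemma_moment}
Let $k=d^2$.
For every $U\subset V$ we have
\begin{align*}
\Erw\Big[Z\Big(\sum_{u\in U}w_\tau(u)\Big)^k\Big]\leq\eul\,p^{|S|}\big(p|U|+\eul^{-d/2}\big)^k.
\end{align*}
\end{lemma}
\begin{proof}
Expand the power into a sum over $(u_1,\ldots,u_k)\in U^k$.
Going through $i=1,\ldots,k$ in order, call $i$ {\em new} if $u_i$ is far from all vertices of $S$ and from all $u_j$ such that $j<i$ is new.
Let $J$ be the set of new indices.
Then $T=\{u_j:j\in J\}$ has size $|J|$ and is disjoint from $S$, and $S\cup T$ is scattered.

Given $J$, there are at most $|U|^{|J|}$ choices for $(u_j)_{j\in J}$.
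Every other $u_i$ is close to a vertex of $S\cup T$.
So it can be chosen in at most $(d+k)m$ ways, and its weight is at most $q$ by Lemma~\ref{Lemma_bounded}.
Since $2\eta(d+k)^2\leq1$, Lemma~\ref{Lemma_product} bounds the expectation by
\begin{align*}
\sum_{J\subset\{1,\ldots,k\}}\eul\,p^{|S|}\,(p|U|)^{|J|}\big((d+k)mq\big)^{k-|J|}=\eul\,p^{|S|}\big(p|U|+(d+k)mq\big)^k.
\end{align*}
Finally, {\bf A3} implies that $(d+k)mq\leq\eul^{-d/2}$.
\end{proof}

\begin{corollary}\label{Cor_retire}
We have $\Erw[Z\,\one\{\cR\}]\leq\eul^{-d/3}p^{|S|}$.
\end{corollary}
\begin{proof}
Recall that $w_\tau(u)=W(u)$ for $u\leq\tau$.
Hence, on $\cR$ there is $v\in S$ for which one of the following two events occurs:
\begin{align}
\sum_{u\in N(v)}w_\tau(u)&>(1+1/d)a,\label{eqbad1}\\
\sum_{u\in N(v)\cap N(v')}w_\tau(u)&>\eta\qquad\text{for some $v'$ far from $v$.}\label{eqbad2}
\end{align}
We apply Markov's inequality and Lemma~\ref{Lemma_moment} to each of them.

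Since $p|N(v)|\leq a$ and $a\geq1/2$, the expectation of $Z$ on the event \eqref{eqbad1} is at most
\begin{align*}
\eul\,p^{|S|}\left(\frac{1+2\eul^{-d/2}}{1+1/d}\right)^{d^2}\leq\eul^{-d/2}p^{|S|}.
\end{align*}
With respect to \eqref{eqbad2}, conditions {\bf A2} and {\bf A4} give $p|N(v)\cap N(v')|\leq2d^{-6}$.
Moreover, by {\bf A1} the intersection is non-empty for at most $d^{10d}$ vertices $v'$.
Therefore, the expectation of $Z$ on the event \eqref{eqbad2} is at most
\begin{align*}
d^{10d}\,\eul\,p^{|S|}\left(\frac{2d^{-6}+\eul^{-d/2}}{d^{-5}}\right)^{d^2}\leq d^{10d}\,\eul\,p^{|S|}(3/d)^{d^2}\leq\eul^{-d/2}p^{|S|}.
\end{align*}
Summing over the at most $d$ vertices $v\in S$ completes the proof.
\end{proof}

\begin{lemma}\label{Lemma_lower}
If $S$ is independent, then $\Erw[Z]\geq p^{|S|}$.
\end{lemma}
\begin{proof}
Let $s_u$ be the number of $v\in S$ with $u\in N(v)$, and let
\begin{align*}
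M_t=\prod_{v\in S}z_t(v)\prod_{u\leq t:\ s_u\geq1}(1-W(u))^{s_u-1}.
\end{align*}
We claim that $M_{\min\{t,\tau\}}$ is a martingale.
Consider a step $t\leq\tau$, so that no vertex of $S$ is retired at time $t-1$.
If $t\in S$, then $s_t=0$ because $S$ is independent, and $W(t)=y_{t-1}(t)$.
Thus the only change is that the factor $y_{t-1}(t)$ is replaced by an indicator with the same conditional mean.
If $t\notin S$ and $s_t=0$, then $M_t=M_{t-1}$.
If $t\notin S$ and $s_t\geq1$, then $M_t=M_{t-1}\one\{t\notin\vI\}/(1-W(t))$, which has conditional mean $M_{t-1}$.

Consequently, $p^{|S|}=\Erw[M_\tau]\leq\Erw[Z]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_corr}]
Equation \eqref{eqZ} and Lemma~\ref{Lemma_product} with $T=\emptyset$ show that
\begin{align}\label{equpper}
\pr[S\subset\vI]\leq p^{|S|}\exp(2\eta|S|^2),
\end{align}
which implies (i).
Assertion (ii) follows from \eqref{eqZ}, Corollary~\ref{Cor_retire} and Lemma~\ref{Lemma_lower}.
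\end{proof}

\subsection{Proof of Proposition~\ref{Prop_count}}\label{Sec_count}
Let $\cE$ be the event that
\begin{align*}
\big||\vI|-\mu\big|\leq\mu/d\qquad\text{and}\qquad\sum_{v\in V}W(v)\geq|\vI|-\mu/d.
\end{align*}

\begin{lemma}\label{Lemma_typical}
We have $\pr[\cE]\geq1/2$.
\end{lemma}
\begin{proof}
Proposition~\ref{Prop_corr} shows that $(1-\eul^{-d/3})\mu\leq\Erw|\vI|\leq2\mu$.
By \eqref{equpper}, far pairs contribute at most $\eul^{8\eta}\mu^2$ to $\Erw|\vI|^2$.
For $u<v$ Lemma~\ref{Lemma_bounded} gives $\pr[u,v\in\vI]\leq q\,\pr[u\in\vI]$.
Hence close pairs, including the diagonal, contribute at most $(1+2mq)\Erw|\vI|\leq3\mu$.
Since $\mu\geq d^5$, we obtain
\begin{align*}
\Erw\big[(|\vI|-\mu)^2\big]\leq\big(\eul^{8\eta}-1+2\eul^{-d/3}\big)\mu^2+3\mu\leq12d^{-5}\mu^2.
\end{align*}
Further, $|\vI|-\sum_vW(v)$ is a sum of martingale differences, and its second moment is at most $\Erw\sum_vW(v)=\Erw|\vI|\leq2\mu$.
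Thus, Chebyshev's inequality yields $\pr[\cE]\geq1-14d^{-3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_count}]
The outcome $I$ of $\vI$ determines all the weights $W(v)$.
If $I$ is an outcome for which $\cE$ occurs, then Lemma~\ref{Lemma_bounded} gives
\begin{align*}
\pr[\vI=I]=\prod_{v\in I}W(v)\prod_{v\notin I}(1-W(v))
\leq q^{|I|}\exp\Big(q|I|-\sum_{v\in V}W(v)\Big)\leq(q/\eul)^{|I|}\eul^{2\mu/d}.
\end{align*}
By Lemma~\ref{Lemma_typical} there is an integer $j$ with $|j-\mu|\leq\mu/d$ such that $\pr[\cE,\,|\vI|=j]\geq1/(2n+2)$.
Hence the number $i_j$ of independent sets of size $j$ satisfies
\begin{align*}
i_j\geq\frac{(\eul/q)^j\eul^{-2\mu/d}}{2n+2}.
\end{align*}
The probability that $j$ random vertices are distinct and independent equals $j!\,i_j/n^j$.
Using $j!\geq(j/\eul)^j$ and $qn=\mu\eul^b$, we find
\begin{align*}
(2n+2)\frac{j!\,i_j}{n^j}\geq\Big(\frac j\mu\Big)^j\eul^{-bj-2\mu/d}
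\geq\exp\Big(-\mu\Big(1+\frac1d\Big)\Big(b+\frac2d\Big)-\frac{2\mu}d\Big)\geq\exp\big(-(1+14/d)a\mu\big).
\end{align*}
The last step uses \eqref{eqabq} and $a\geq1/2$.
Since $N\leq j$, the probability for $N$ vertices is at least as large.
\end{proof}

\section{From graphs to packings}\label{Sec_packings}

\subsection{Outline}
Let $K$ be a convex body, let $B=K-K$ and let $\|\cdot\|$ be the norm with unit ball $B$.
By John's theorem we may assume, after a linear change of coordinates, that
\begin{align}\label{eqJohn}
\{|x|\leq1\}\subset B\subset\{|x|\leq\sqrt d\}.
\end{align}
This change preserves reduced densities, and it turns the cubes $\Lambda_N$ into dilates of a fixed parallelepiped.
For balls of diameter one no change is needed.
Let
\begin{align*}
h=d^{-4},\qquad\xi=d^{-3},\qquad C=[-h/2,h/2)^d,\qquad A=(1+3\xi)B.
\end{align*}
The cells $v+C$ with $v\in h\ZZ^d$ partition $\RR^d$, and $C\subset\xi B$.

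For a finite set $V\subset h\ZZ^d$ let $G_V$ be the graph in which distinct $u,v\in V$ are adjacent iff $\|u-v\|\leq1+2\xi$.
We order $V$ lexicographically.
With $\|\cdot\|_*$ the norm associated with $A$ in Section~\ref{Sec_pre}, we call $u,v$ close if $\|u-v\|_*\leq8\ln d$.
The triangle inequality shows that for $x\in u+C$ and $y\in v+C$,
\begin{align}
u,v\text{ distinct and non-adjacent}\quad&\Longrightarrow\quad\|x-y\|>1,\label{eqcell1}\\
\|x-y\|>1+4\xi\quad&\Longrightarrow\quad u,v\text{ distinct and non-adjacent.}\label{eqcell2}
\end{align}
Finally, set
\begin{align}\label{eqDm}
D=\frac{\vol(A)}{2h^d},\qquad m=2D\left(\frac{25\ln d}{\sqrt d}\right)^d.
\end{align}
The factor $1/2$ in the definition of $D$ is the gain from the sweep.

\begin{proposition}\label{Prop_grid}
Let $1\leq\ph\leq\ph_*$, let $\rho=\ph/\vol(B)$ and suppose that $\rho h^d\leq p\leq(1+2/d)\rho h^d$.
Then $(G_V,D,m,p)$ is admissible for every finite non-empty $V\subset h\ZZ^d$, and
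\begin{align}\label{eqa}
a=pD\leq(1+2/d)(1+4d^{-2})\ph/2.
\end{align}
\end{proposition}

\noindent
We prove Proposition~\ref{Prop_grid} in Section~\ref{Sec_grid}.
The main results follow from it and from Propositions~\ref{Prop_corr} and~\ref{Prop_count}.

\begin{proof}[Proof of Theorem~\ref{Thm_packing}]
Here $B$ is the Euclidean unit ball.
If $|z|>1$, then \eqref{eqkappa} shows that
\begin{align*}
\|z\|_*=\frac{|z|\,\kappa_{d-1}}{(1+3\xi)\kappa_d}>8\ln d.
\end{align*}
Hence every independent set of $G_V$ is scattered.

Let $Q$ be a large cube that is a union of cells, let $V=Q\cap h\ZZ^d$ and let $p=\rho h^d$.
By Proposition~\ref{Prop_grid} we may take the random independent set $\vI$ from Proposition~\ref{Prop_corr}.
Obtain $\vX_Q$ by placing one uniformly random point in the cell of each $v\in\vI$, independently.
By \eqref{eqcell1} this is a packing.

If $x_1,\ldots,x_k\in Q$ lie in the cells of distinct vertices $v_1,\ldots,v_k$, then the $k$-th correlation function of $\vX_Q$ at $(x_1,\ldots,x_k)$ equals $h^{-dk}\pr[v_1,\ldots,v_k\in\vI]$.
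At all other points it vanishes.
Therefore, Proposition~\ref{Prop_corr}~(i) shows that $\vX_Q$ satisfies assertion (i) of the theorem.
Since $4\xi\leq d^{-2}$, Proposition~\ref{Prop_corr}~(ii) and \eqref{eqcell2} show that $\vX_Q$ satisfies assertion (ii) for $x_1,\ldots,x_k\in Q$.

It remains to make the packing invariant.
Translate $\vX_Q$ so that a uniformly random point of $Q$ is moved to the origin, and then apply a uniformly random rotation about the origin.
The space of packings is compact and metrisable in the vague topology.
Hence, as the side length of $Q$ tends to infinity, a subsequence of these processes converges in distribution to a random packing $\vX$.
The limit is invariant under translations and rotations.

For a continuous and compactly supported $f\geq0$, the sum of $f$ over the $k$-tuples of distinct points is a bounded continuous function on the space of packings.
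Moreover, the probability that the translated and rotated cube contains any given bounded set tends to one.
Thus, upon integrating against such $f$, both bounds pass to the limit.
The upper bound implies that the $k$-th factorial moment measure of $\vX$ has a density, and this density has a version that satisfies (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_entropy}]
We fix $d$, $K$, $\ph$ and let $N\to\infty$.
Let $V$ be the set of $v\in h\ZZ^d$ whose cells are contained in $\Lambda_N$, and let $n=|V|$.
Then $nh^d=(1-o(1))\vol(\Lambda_N)$.
With $p=(1+2/d)\rho h^d$ we obtain $\mu=pn=(1+2/d-o(1))N$.
Hence $\mu\geq d^5$ and $N\leq(1-1/d)\mu$ for large $N$.

With probability $\exp(-o(N))$ all $N$ random points fall into cells of $V$.
Given this event, their cells are independent and uniformly distributed.
By \eqref{eqcell1} the points form a packing if the corresponding vertices are distinct and independent.
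Therefore, Propositions~\ref{Prop_count} and~\ref{Prop_grid} yield
\begin{align*}
s_K(\ph)\geq-\Big(1+\frac{14}d\Big)\Big(1+\frac2d\Big)a
\geq-\Big(1+\frac{14}d\Big)\Big(1+\frac2d\Big)^2\Big(1+\frac4{d^2}\Big)\frac\ph2
\geq-\Big(1+\frac{20}d\Big)\frac\ph2,
\end{align*}
as claimed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_pressure}]
Let $\ph=\min\{\ln\hat\lambda,\ph_*\}$, so that $\ph=(1-o(1))\ln\hat\lambda$.
Retaining a single term of $\Xi$, we obtain $\Xi(\Lambda_N)\geq(\lambda N/\rho)^NP_N/N!$.
Thus, Stirling's formula and Theorem~\ref{Thm_entropy} show that
\begin{align*}
\pi_K(\lambda)\geq\ph\big(\ln\hat\lambda-\ln\ph+1+s_K(\ph)\big)\geq\Big(\frac12-o(1)\Big)\ln^2\hat\lambda,
\end{align*}
as desired.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_grid}}\label{Sec_grid}
If $u$ is adjacent to $v$, then $u+C\subset v+A$.
Hence at most $\vol(A)/h^d=2D$ non-zero vectors $z\in h\ZZ^d$ satisfy $\|z\|\leq1+2\xi$.
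This set of vectors is symmetric, and exactly one of $v+z$ and $v-z$ precedes $v$ in the lexicographic order.
Thus $v$ has degree at most $2D$, and $|N(v)|\leq D$.
Furthermore, \eqref{eqJohn} gives $2D\leq(3\sqrt d/h)^d\leq d^{5d}$.
This proves {\bf A1}.

The cells of the common neighbours of $u$ and $v$ are contained in $(u+A)\cap(v+A)$.
If $u,v$ are far, then by Lemma~\ref{Lemma_overlap} this set has volume at most $d^{-8}\vol(A)$.
Hence {\bf A2} holds.

We have $a=pD=\frac12ph^{-d}(1+3\xi)^d\vol(B)$ and $(1+3\xi)^d\leq1+4d^{-2}$.
This implies \eqref{eqa} and $a\geq\ph/2$, and thus {\bf A4}.

Coming to {\bf A3}, Lemma~\ref{Lemma_overlap} shows that $\|z\|_*\leq1$ for all $z\in C$.
So the cells of the vertices close to $v$ lie within $\|\cdot\|_*$-distance $8\ln d+1$ of $v$.
By Fact~\ref{Fact_Petty} and \eqref{eqkappa}, the number of these vertices is at most
\begin{align*}
(8\ln d+1)^d(2\pi/d)^{d/2}\vol(A)h^{-d}\leq m.
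\end{align*}
Moreover, \eqref{eqabq}, \eqref{eqa} and \eqref{eqphistar} yield
\begin{align*}
b\leq(1+5/d)\ph/2\leq\ph_*/2+3\ln d,\qquad\text{whence}\qquad\eul^b\leq d^3\,d^{d/2}(\ln d)^{-3d/2}.
\end{align*}
Combining this bound with \eqref{eqDm} and $a\leq d^2$, we conclude that
\begin{align*}
mq=2a\,\eul^b\left(\frac{25\ln d}{\sqrt d}\right)^d\leq2d^5\left(\frac{25}{\sqrt{\ln d}}\right)^d\leq\eul^{-d}.
\end{align*}
Thus {\bf A3} holds, and the proof is complete.\qed

\section{Dense packings and the entropy}\label{Sec_converse}

\noindent
Finally, we show that a dense packing forces a large entropy at lower densities, because its particles then have room to move independently.

\begin{proof}[Proof of Proposition~\ref{Prop_converse}]
Dilate the set of centres of the given packing by the factor $\eul^\beta$.
The resulting set has density greater than $\rho=\ph/\vol(B)$, and its points have pairwise $\|\cdot\|$-distances at least $\eul^\beta>1+\beta$.
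By averaging over translations, for large $N$ some translate of this set contains $N$ points $c_1,\ldots,c_N$ such that $c_i+(\beta/2)B\subset\Lambda_N$ for all $i$.
The sets $c_i+(\beta/2)B$ are disjoint, and any choice of one point from each of them is a packing.
Therefore,
\begin{align*}
P_N\geq N!\left(\frac{(\beta/2)^d\vol(B)}{N/\rho}\right)^N\geq\left(\frac{\ph(\beta/2)^d}\eul\right)^N.
\end{align*}
Since $\ph\geq1$, the assertion follows.
\end{proof}

\end{document}
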